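\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\D}{\Delta}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Isom}{Isom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
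\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The optimal constant in logarithmic Bend-and-Break}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\D$ be an effective divisor on a smooth $n$-dimensional Deligne--Mumford stack with projective moduli, in characteristic zero. We show that every $(K+\D)$-negative curve not contained in $\D$ lies in the closure of a family of affine lines which miss $\D$ and satisfy the Miyaoka--Mori degree bound with the optimal constant $n+1$. Nothing is assumed about the boundary or the stabilisers. The closure is necessary: if the lines must meet the curve, the constant is at least $2n-O(n/\log n)$. In any characteristic we prove logarithmic Bend-and-Break for tame stacks without a degree bound, and the cone theorem with the constant $n+1$.
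\end{abstract}

\maketitle

\section{Introduction}

When maps from a curve to the complement of a divisor $\D$ degenerate, trees of rational curves bubble off. The bubbles at the ends of a tree are affine lines, but they may lie in $\D$. The bubble through a marked point does not lie in $\D$, but it may meet $\D$ many times. The main point of this paper is that, for a suitably generic degeneration of free curves, the bubble through the marked point is itself an end. This leads to the following statement, where an \emph{affine line} is a non-constant map from $\A^1$, and its degree is that of the induced map from $\PP^1$ to the moduli space.

\begin{thm}\label{thm:main}
Let $\cX$ be a smooth proper Deligne--Mumford stack of dimension $n$ with projective moduli, over an algebraically closed field of characteristic zero. Let $\D$ be an effective divisor and $H$ a nef $\Q$-divisor on $\cX$. Let $f:C\to\cX$ be a map from a smooth projective curve with $f(C)\not\subset\D$ and $(K_\cX+\D)\cdot C<0$. Then there are a variety $T$ and a family of affine lines $g:\A^1\times T\to\cX\setminus\D$ such that the closure of the image of $g$ contains $f(C)$, and the members of the family have degree
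\begin{equation}\label{eq:main}
H\cdot g\ \le\ (n+1)\,\frac{H\cdot C}{-(K_\cX+\D)\cdot C}.
\end{equation}
\end{thm}

The constant is attained by $\PP^n$. When $C$ moves in a covering family we get dominant families of affine lines.

\begin{cor}\label{cor:cover}
Let the characteristic be zero.
\begin{enumerate}
\item[(i)] Let $\cX,\D$ be as above, with $K_\cX+\D$ not pseudo-effective. Let $H$ be ample, and let $\tau_0$ be the least number for which $K_\cX+\D+\tau_0H$ is pseudo-effective. Then $\cX\setminus\D$ is dominated by affine lines with $H\cdot g\le (n+1)/\tau_0$. If $\D$ is snc, every dominant family of least $H$-degree satisfies
$$1\le -(K_\cX+\D)\cdot g\le \tau_0\,H\cdot g\le n+1.$$
\item[(ii)] Let $X$ be a normal projective variety with $-K_X$ an ample $\Q$-Cartier divisor. Then its smooth locus is dominated by affine lines with $-K_X\cdot g\le\dim X+1$.
\end{enumerate}
\end{cor}

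For varieties without boundary, \eqref{eq:main} was proved by Miyaoka and Mori \cite{MM} with the constant $2n$, and by Jovinelly, Lehmann and Riedl \cite{JLR} with $n+1$. McQuillan and Pacienza \cite[Remark 1.1, Proposition 4.7]{MP} obtained the constant $2n$ for stacks with boundary. To keep their lines out of $\D$ they assume that the moduli of the boundary strata contain no affine lines, and that $\cX\setminus\D$ is \'etale over its moduli. Without such hypotheses, the mere existence of an affine line through a general point of $C$ was a conjecture of Keel and McKernan \cite[Conjecture 1.11]{KM}. Chen and Tseng \cite{CT} recently proved it for complex varieties with snc boundary, using the jet method of Guo and Xie \cite{GX}. It was extended to root stacks in \cite{CT2,Xu}, and Xu \cite{Xu} deduced that the smooth locus of a klt Fano variety contains a free rational curve. The degree bound in \cite{CT} depends on a projective embedding and its equations. To our knowledge no constant depending only on $n$ was known in Theorem \ref{thm:main} or Corollary \ref{cor:cover}, even for varieties.

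If $\cX$ is a variety and $\D=0$, one can specialise the family in Theorem \ref{thm:main} to get a rational curve satisfying \eqref{eq:main} through each point of $C$. One would like the same with a boundary, at least for a general point of $C$. This is false, by Example \ref{ex:main}:

\begin{thm}\label{thm:counter}
For $n\ge3$ let $a=a(n)\sim n/\log n$ be the least integer with $\sum_{j=1}^a\lfloor a/j\rfloor\ge n$. In characteristic zero there are a smooth projective $n$-fold $X$, an snc divisor $\D$, a nef and big divisor $H$ and a $(K_X+\D)$-negative curve $C\not\subset\D$ with $H\cdot C>0$, such that every affine line $g$ in $X\setminus\D$ which meets $C$ has
$$H\cdot g\ \ge\ 2(n-a)\,\frac{H\cdot C}{-(K_X+\D)\cdot C}.$$
The number $2(n-a)$ exceeds $n+1$ for $n=14$ and for all large $n$.
\end{thm}

Much of the argument is independent of the characteristic. For all smooth tame stacks, Theorem \ref{thm:anychar} gives an affine line in $\cX\setminus\D$ through a general point of $C$, and an affine line in some stratum which satisfies \eqref{eq:main}. The second assertion implies a cone theorem.

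\begin{thm}\label{thm:cone}
Let $\cX$ be a smooth proper tame Deligne--Mumford stack of dimension $n$ with projective moduli $X$, over any algebraically closed field, and let $\D$ be an snc divisor. There are countably many affine lines $g_i$, each in a stratum of $(\cX,\D)$, such that $0<-(K_\cX+\D)\cdot g_i\le n+1$ and
$$\NE(X)=\NE(X)_{K_\cX+\D\ge0}+\sum_i\R_+[g_i].$$
The rays $\R_+[g_i]$ are locally discrete in the half-space $K_\cX+\D<0$.
\end{thm}

This is \cite[Proposition 5.3]{MP} with $n+1$ for $2n$, an improvement predicted there. For varieties in characteristic zero it is known in greater generality; see \cite{Fu,FJLR}. Two questions remain open. We do not know whether Theorem \ref{thm:main} holds in positive characteristic. Nor do we know whether the lines through a general point of $C$ can always be chosen to satisfy the bound with $2n$, which by Theorem \ref{thm:counter} would be asymptotically optimal. We also do not treat the singular stacks allowed in \cite[Proposition 4.7]{MP}.

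The proof has two steps, and uses neither Frobenius nor reduction modulo $p$. In \S\ref{S:looking} we construct families of affine lines which have, asymptotically, as many parameters per unit of degree as $C$ predicts. The jet spaces and the truncation of jets to polynomials come from \cite{GX}, and the encoding of the boundary by a frame comes from \cite{CT}. Those papers extract one curve from the jet space. We cut the jet space down one dimension at a time, in the manner of Zhang's successive minima \cite{Zh}, and this is what counts the parameters. (Large families of rational curves on projective varieties are constructed by other means in \cite{JLR2}.) In \S\ref{S:bb} we break these families. That $n+1$ parameters suffice for each bubble is the idea of \cite{JLR}. What we add is Claim \ref{claim:key}, which keeps the bubbles off the boundary. The choice of valuation there is similar in spirit to the skeletal curves of Keel and Yu \cite{KY}.

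\section{Preliminaries}

\subsection{Set-up}\label{SS:setup}

The ground field $k$ is algebraically closed. A \emph{stack} is an integral proper tame Deligne--Mumford stack $\cX$ over $k$ with projective moduli $\pi:\cX\to X$. From now on $\cX$ is smooth of dimension $n$, and $\D$ is an effective divisor with irreducible components $\D_i$. The \emph{strata} are the substacks $\bigcap_{i\in I}\D_i\setminus\bigcup_{j\notin I}\D_j$, including $\cX\setminus\D$. We identify $\Q$-Cartier divisors on $\cX$ and on $X$, and use three known facts.
\begin{enumerate}
\item[(F1)] \'Etale locally on $X$, the stack $\cX$ is $[Z/\Gamma]$, with $Z$ affine and $\Gamma$ finite of order invertible in $k$ \cite[Lemma 2.2.3]{AV}.
\item[(F2)] There is a vector bundle on $\cX$ whose frame bundle is an algebraic space \cite[Theorem 4.4]{Kr}.
\item[(F3)] Every integral curve in $X$ is the image of a smooth projective curve mapping to $\cX$; cf.\ \cite[Proposition 2.4]{MP}.
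\end{enumerate}

\begin{defn}
An \emph{affine line} over a field $F\supset k$ is a morphism $g:\A^1_F\to\cX$ such that the extension $\bar g:\PP^1_F\to X_F$ of $\pi g$ is not constant. We put $H\cdot g=\deg\bar g^*H$. We write $r(g)$ for the transcendence degree over $k$ of the field of definition of $\bar g$.
\end{defn}

If $H$ is very ample, $\bar g$ is given by a vector $G=(G_0,\dots,G_M)$ of polynomials without common factor. Their largest degree is $H\cdot g$, and the ratios of their coefficients generate the field of definition. An affine line over $F$ descends to a finitely generated field, and so spreads out to a family $\A^1\times T\to\cX$ of affine lines over $k$. Shrinking $T$, the members have the same degrees as $g$, and lie in any given stratum containing $g$. The images of $g$ and of the family have the same closure. We call $g$ \emph{dominant} if this closure is $\cX$.

\begin{rmk}\label{rmk:discrete}
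For a fixed nef $\Q$-divisor $H$ the degrees $H\cdot g$ are non-negative with bounded denominator, so every non-empty collection of affine lines has a member of least degree. Suppose we wish to show, for each nef $H$, that a given collection has a member with $H\cdot g\le c(H)$, where $c$ is linear. It is then enough to treat very ample $H$, and to allow an arbitrarily small error.
\end{rmk}

\subsection{Discs and bubbles}\label{SS:discs}

Let $\kappa\supset k$ be algebraically closed, $\fo=\kappa[[s]]$ and $L=\kappa((s))$, with its absolute value. We freely replace $s$ by a root of $s$. Let $g$ be an affine line in $\cX\setminus\D$ over $L$, let $H$ be very ample, and let $G$ be as above.

For a disc $B=\{|t-t_0|\le|\lambda|\}$ with coordinate $w=(t-t_0)/\lambda$, let $G^B(w)$ be a scalar multiple of $G(t_0+\lambda w)$ which has entries in $\fo[w]$ and is non-zero modulo $s$. Let $e(B)$ be the degree of its reduction. By the Newton polygon, $e(B)$ is the number of zeros in $B$ of a general $k$-linear combination of the $G_j$. Hence $e$ is monotone, and
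\begin{equation}\label{eq:mass}
\sum_i e(B_i)\le H\cdot g\qquad\text{for disjoint discs }B_i.
\end{equation}

For $t_0\in L$, scale $G$ so that $\max_j|G_j(t_0)|=1$, and take $|\lambda|$ maximal such that $G(t_0+\lambda w)$ has entries in $\fo[w]$. Call the resulting disc $B(t_0)$. It is the smallest disc about $t_0$ with $e>0$, and $G(t)\equiv G(t_0)$ modulo $s$ whenever $|t-t_0|<|\lambda|$.

The next lemma describes the ends of a bubble tree; compare \cite[Lemma 3.8, Proposition 3.9]{MP}.

\begin{lem}\label{lem:end}
Suppose that $e(B)>0$ and that the entries of $G^B$ generate the unit ideal of $\fo[w]$. Then the reduction of $G^B$ comes from an affine line over $\kappa$, of degree $e(B)$, which lies in a stratum.
\end{lem}

\begin{proof}
The vector $G^B$ extends $\pi g$ to $\A^1_\fo\to X$, and the special fibre is a map of degree $e(B)$. By (F1), \'etale locally on $\A^1_\fo$ the map $g$ is a $\Gamma$-torsor over $\{s\neq0\}$ with an equivariant map to $Z$. After extracting a root of $s$, the torsor extends across $s=0$ by Abhyankar's lemma \cite[XIII, \S5]{SGA1}. The map to $Z$ extends too, since the torsor is normal and $Z$ is finite over $Z/\Gamma$. These extensions glue, because $\cX$ has finite diagonal and $\A^1_\fo$ is normal. So $g$ extends to $\A^1_\fo\to\cX$. Each $\D_i$ pulls back to a Cartier divisor supported in the special fibre, so it either contains that fibre or misses it.
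\end{proof}

\subsection{Dimension counts}

\begin{lem}\label{lem:count}
Suppose that $k$ has characteristic zero and $\D$ is snc. Let $g$ be a dominant affine line in $\cX\setminus\D$, over the algebraic closure $F$ of a finitely generated field. For some $a\ge1$ the map $g(t^a)$ extends to $g_a:\PP^1_F\to\cX$, the bundle $E=g_a^*T_\cX(-\log\D)$ is globally generated, and
$$-(K_\cX+\D)\cdot g\ \ge\ \max\{1,\ r(g)-n\}.$$
\end{lem}

\begin{proof}
The extension exists by the valuative criterion and Puiseux's theorem. Consider the derivations $\partial+(\alpha+\beta t)\partial_t$ of $F[t]$, with $\partial\in\Der(F/k)$ and $\alpha,\beta\in F$. Applied to $g$ they give sections of $g^*T_\cX$. Near $\infty$ these derivations lift to logarithmic derivations of the cover $t\mapsto t^a$, so the sections pull back to a subspace $V\subset H^0(E)$. Since $g$ is dominant, $V$ generates $E$ generically. Thus $E=\bigoplus_{j=1}^n\cO(b_j)$ with all $b_j\ge0$.

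The sections $\partial_tg$ and $t\partial_tg$ are independent over $F$ but proportional over $F(t)$, so $\dim V\ge n+1$. If $\partial g=0$ with $\partial\in\Der(F/k)$, then $\partial G$ is proportional to $G$, necessarily by a constant, and so $\partial$ kills the field of definition of $\bar g$. Hence $\dim V\ge r(g)$. Finally, every non-zero element of $V$ vanishes at $0$ to an order divisible by $a$. Filtering $V$ by this order gives
$$\dim V\le\sum_j(\lfloor b_j/a\rfloor+1)\le -(K_\cX+\D)\cdot g+n.\qedhere$$
\end{proof}

\section{Looking for affine lines}\label{S:looking}

In this section the characteristic is arbitrary, and $C$ is a smooth connected projective curve.

\subsection{Slopes of cones}

A \emph{cone} is $W=\Spec\cB$, where $\cB=\bigoplus_{j\ge0}\cB_j$ is a finitely generated graded sheaf of $\cO_C$-domains with $\cB_0=\cO_C$. Let $\rho$ be its relative dimension. If $\rho\ge1$, the projective variety $P=\Proj\cB$ has dimension $\rho$. It carries the relatively ample $\Q$-divisor class $\zeta$ of $\cO(1)$, and the pull-back $\ff$ of a point of $C$. Put
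$$\deg W=\zeta^{\rho-1}\cdot\ff>0,\qquad \mu(W)=-\zeta^{\rho}/\deg W.$$
If $\rho=0$, that is $W=C$, put $\mu(W)=0$.

\begin{lem}\label{lem:cut}
Let $\sigma\in k(W)$ be non-zero and homogeneous of weight $j\ge1$. Let $A$ be a divisor on $C$ such that, for each $c\in C$ and local equation $\alpha$ of $A$ at $c$, the function $\alpha\sigma$ is integral over $\cB\otimes\cO_{C,c}$. Then there is a closed subcone $W'\subset W$ of relative dimension $\rho-1$ with
$$\mu(W')\ge\mu(W)-\frac{\deg A}{j}.$$
If $\sigma\in\cB\otimes k(C)$, then $\sigma$ vanishes on $W'$.
\end{lem}

\begin{proof}
Put $\epsilon=\deg A/j$. For $l$ sufficiently divisible, $\sigma^l$ is a section of $\cO(lj)\otimes\cO_C(lA)$ on the normalisation of $P$. Its divisor gives an effective $\Q$-cycle of class $\zeta+\epsilon\ff$ on $P$. If $\rho=1$ this says $\mu(W)\le\epsilon$, and we take $W'=C$. Otherwise let $W_i$ be the cones over the horizontal components, and $a_i$ their coefficients. Intersecting with $\zeta^{\rho-2}\ff$ gives $\sum a_i\deg W_i=\deg W$. Since $\zeta^{\rho-1}$ is positive on the vertical components, intersecting with it gives
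$$\sum a_i\deg W_i\cdot\mu(W_i)\ge(\mu(W)-\epsilon)\deg W.$$
So some $W_i$ will do.
\end{proof}

We call the passage from $W$ to $W'$ \emph{cutting by $\sigma$}, and $\deg A/j$ its \emph{cost}.

Let $\fP$ be a formal scheme over $C$ with a section, which is Zariski locally $\Spf\cO_C[[y_1,\dots,y_\nu]]$ with the section $y=0$. Let $\cN$ be the normal bundle of the section. The $m$-jets in the fibres of $\fP\to C$ based at the section form a cone $J_m$ of relative dimension $\nu m$. Its local coordinates are the coefficients of $y_i(t)=\sum_{j=1}^my_i^{(j)}t^j$, and $y_i^{(j)}$ has weight $j$. Put $\ell_m=\sum_{j=1}^m1/j$.

\begin{lem}[{\cite[Proposition 2.4]{GX}}]\label{lem:harmonic}
$\mu(J_m)=\ell_m\deg\cN$.
\end{lem}

\begin{proof}
By Riemann--Roch, $\mu$ depends only on the ranks and degrees of the graded pieces of $\cB$. Filter $\cB$ by the powers of the irrelevant ideal, and then filter $\cN$ with line bundle quotients $\cN_i$. This reduces us to the symmetric algebra on one copy of each $\cN_i^{-1}$ in each weight $j\le m$. The coordinates are then global and have no common zero, so $\prod_{i,j}(\zeta+j^{-1}\deg\cN_i\cdot\ff)=0$. Expand, using $\ff^2=0$.
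\end{proof}

\subsection{The cutting algorithm}

Let $f:C\to\cX$ satisfy $f(C)\not\subset\D$, let $H$ be very ample on $X$, and suppose that
$$d:=-(K_\cX+\D)\cdot C>0.$$
Put $h=H\cdot C$, which is positive. We first set up a space of jets on which enough global functions are available.

Let $V_1=\pi^*\cO(H)$, let $V_2=\cO(\D)$, and let $V_3$ be a bundle as in (F2), of rank $v$. Let $Q\to\cX$ be the space of frames of all three, a torsor under $\mathbf G=\mathbb G_m^2\times GL_v$. A basis $x_0,\dots,x_M$ of $H^0(X,H)$ and the equation $\sigma_\D$ of $\D$ become functions on $Q$. Over a chart (F1), $Q$ is the quotient of an affine scheme by a free action of $\Gamma$. So $Q\to X$ is affine, and the open sets $\{x_i\ne0\}$ of $Q$ are affine. We can therefore find a finitely generated algebra $R\subset\cO(Q)$ with
\begin{equation}\label{eq:Q}
Q=\Spec R\setminus\{x_0=\dots=x_M=0\}.
\end{equation}
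Fix finitely many generators $\phi_i$ of $R$, among them $x_0,\dots,x_M$ and $\sigma_\D$. Fix $b\ge1$ such that their relations are generated in degree at most $b$.

Let $\fX$ be the completion of $C\times\cX$ along the graph of $f$, that is, the formal spectrum of the pull-back by $f$ of the principal parts of $\cX$; cf.\ \cite[\S2.3]{MP}. It is locally $\Spf\cO_C[[y_1,\dots,y_n]]$, with normal bundle $f^*T_\cX$. Choose frames $\mathbf v_i$ of $f^*V_i$ over a dense open set $C^\circ\subset C$.

We modify $V_3$ on $\fX$ to make it trivial along $C$. Near each $c\notin C^\circ$ choose a frame $\mathbf e$ of $V_3$ on $\fX$, and write $\mathbf v_3=\mathbf e|_C\cdot a_c$ with $a_c\in GL_v(k(C))$. Let $V'_3$ be the bundle on $\fX$ which equals $V_3$ over $C^\circ$ and has the frame $\mathbf e\cdot a_c$ near $c$. Then $\mathbf v_3$ trivialises $V_3'|_C$. Put $V_1'=V_1$ and $V_2'=V_2$. Let $\fP\to\fX$ be the completion, along the identity section over $C$, of the product of the three torsors $\Isom(V'_i|_C,V'_i)$, where $V_i'|_C$ is pulled back by $\fX\to C$. Let $\nu$ be its relative dimension over $C$.

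Over $C^\circ$, taking the images of the $\mathbf v_i$ identifies $\fP$ with the completion of $C^\circ\times Q$ along a section. So the $\phi_i$ are functions on $\fP$ over $C^\circ$. We have the following properties.
\begin{enumerate}
\item[(P1)] The inverse image of $C\subset\fX$ in $\fP$ is the product of $C$ with the formal group of $\mathbf G$. In particular $\deg\cN=-K_\cX\cdot C$.
\item[(P2)] The $x_i$ have poles bounded by the divisor of $\mathbf v_1$, which has degree $h$. At each point of $C$, one of them becomes a unit when multiplied by a local equation of that divisor. Likewise $\sigma_\D$ has poles bounded by a divisor of degree $\D\cdot C\ge0$.
\item[(P3)] All the $\phi_i$ have poles bounded by one effective divisor $A$ on $C$.
\end{enumerate}
The first two are immediate. For (P3), the map to $Q$ near $c\notin C^\circ$ has the form $\mathbf e\cdot a\cdot\gamma$, where $\mathbf e$ is a local lift of $\fX$ to $Q$, $a\in\mathbf G(k(C))$ and $\gamma\in\mathbf G(\cO_\fP)$. The coaction writes $\phi_i(\mathbf e\, a\gamma)$ as a finite sum of products of a function of $\mathbf e$, a function of $a$ and a function of $\gamma$. Only the middle factors have poles.

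On $J_m$ each of our functions $\phi$ has an expansion $\phi(t)=\sum_{j=0}^m\phi^{(j)}t^j$. The coefficient $\phi^{(j)}$ has weight $j$ and obeys the same bound on poles as $\phi$.

\begin{alg}\label{alg}
Start with $W=J_m$. For $j=1,\dots,m$ in turn, cut by $\sigma_\D^{(j)}$ unless it already vanishes on $W$. By Lemma \ref{lem:harmonic} and (P2), we now have $\mu(W)\ge d\,\ell_m$. As long as $W\ne C$, put $F=k(W)$, regard the $\phi_i(t)$ as elements of $F[t]$, and perform the first of the following steps that applies.
\begin{enumerate}
\item[(a)] \emph{Some $\phi_i^{(j)}$ with $j>m/b$ is non-zero.} Cut by it. The cost is at most $b\deg A/m$.

\item[(b)] \emph{The $x_i(t)$ have a greatest common divisor $1+p_1t+\dots+p_lt^l$ with $l\ge1$ and $p_l\ne0$.} By uniqueness of this divisor, $p_l$ is homogeneous of weight $l$. By (P2), for each $c\in C$ some $x_i(t)/x_i(0)$ has coefficients in $\cB\otimes\cO_{C,c}$. The inverses of its roots are integral over that ring, hence so is $p_l$. Cut by $p_l$, at cost $0$.
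\end{enumerate}
Suppose neither step applies. Substituting the $\phi_i(t)$ in a generating relation gives a polynomial of degree at most $m$ which is divisible by $t^{m+1}$, hence zero. So by \eqref{eq:Q} the $\phi_i(t)$ define a map $\A^1_F\to Q$, whose $m$-jet is the generic point of $W$. Let $g:\A^1_F\to\cX$ be its projection. It misses $\D$, since $\sigma_\D(t)$ is a non-zero constant. The point $g(0)$ is the image under $f$ of the generic point of $C$. Put $e=\max_i\deg x_i(t)$.
\begin{enumerate}
\item[(c)] \emph{$e=0$.} Then $\pi g$ is constant. An \'etale chart of $\cX$ is quasi-finite over $X$, so the jet of $g$ in $\fX$ is constant. By (P1), $W$ is contained in the product of $C$ with a graded affine space. Cut by a coordinate of that space which is non-zero on $W$, at cost $0$.

\item[(d)] \emph{$e>0$.} Then $g$ is an affine line with $H\cdot g=e$. Cut by a non-zero $x_i^{(e)}$, at cost $h/e$.
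\end{enumerate}
\end{alg}

The algorithm ends with $\mu=0$, and steps (a)--(c) are too cheap to account for this. That is the content of the next proof.

\begin{prop}\label{prop:large}
Let $0<\tau<d/h$ and $r_0\in\mathbb N$. There is an affine line $g$ in $\cX\setminus\D$ over a finitely generated extension of $k(C)$, such that $g(0)$ is the image under $f$ of the generic point of $C$, and
$$r(g)>\tau\,H\cdot g+r_0.$$
\end{prop}

\begin{proof}
Suppose not, and run Algorithm \ref{alg}. It has at most $\nu m$ steps, so the steps (a), (b) and (c) cost at most $\nu b\deg A$ in total.

Let $r(W)\le\nu m$ be the dimension over $k(C)$ of the closure of the image of the generic fibre of $W$ under the functions $x_i^{(j)}$. No step increases $r(W)$. Step (d) decreases it, because one of these functions is non-zero on $W$ and vanishes on $W'$. In that step $r(W)\le r(g)\le\tau e+r_0$. So its cost $h/e$ is at most $h$, and is at most $\tau h/(r(W)-r_0)$ if $r(W)>r_0$. Adding up all the costs,
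$$d\,\ell_m\le\nu b\deg A+(r_0+1)h+\tau h\,\ell_{\nu m}.$$
The numbers $\nu$, $b$ and $\deg A$ do not depend on $m$. Dividing by $\log m$ and letting $m\to\infty$ gives $d\le\tau h$, a contradiction.
\end{proof}

\section{Log Bend-and-Break}\label{S:bb}

We begin with what cannot be expected. First, a special point of $C$ need not lie on any affine line; compare Campana's example in \cite[Example 4.2]{MP}.

\begin{ex}
Let $C\subset E\times\PP^1$ be the graph of a non-constant function on an elliptic curve $E$. Blow up two points of $(\{e\}\times\PP^1)\setminus C$, and let $\D$ be the exceptional divisor. Then $C$ is $(K+\D)$-negative, but no affine line missing $\D$ passes through the point of $C$ over $e$.
\end{ex}

At a general point of $C$ there are affine lines, but all those of small degree can be removed without touching $C$. The next example proves Theorem \ref{thm:counter}.

\begin{ex}\label{ex:main}
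Let $n$ and $a$ be as in Theorem \ref{thm:counter}, so that $a<n$. Choose integers $n_1=a$ and $0\le n_j\le a/j$ for $2\le j\le a$, with $\sum n_j=n$. Let $\theta$ be the coordinate on $\PP^1$. On the total space of $\cO(1)^{\oplus n}$ take fibre coordinates $y_{j,i}$, $0\le i<n_j$, over $\theta\ne\infty$, and $y_{j,i}/\theta$ over $\theta\ne0$. Since $jn_j\le a$, each
$$P_j=\sum_{0\le i<n_j}\theta^{ji}\,y_{j,i}^{\,j}$$
is a section of the pull-back of $\cO(a)$. The linear form $P_1$ vanishes on no fibre, and its variables occur in no other $P_j$. Hence $V=\{P_1+\dots+P_a=0\}$ is a smooth $n$-fold. It contains the zero section $C$, and $-K_V\cdot C=2+n-a$.

On $S=\{P_1=\dots=P_a=0\}\subset V$ the two expressions
$$z_{j,l}=\sum_{i\ge l}\theta^{j(i-l)}y_{j,i}^{\,j}=-\sum_{i<l}\theta^{-j(l-i-1)}(y_{j,i}/\theta)^j\qquad(0\le l\le n_j)$$
agree. The first is regular for $\theta\ne\infty$ and the second for $\theta\ne0$. So $z_{j,l}$ is a regular function on $S$, and it vanishes on $C$. The closed set $Z=\bigcup_{j,l}\{z_{j,l}=1\}\subset S$ is therefore disjoint from $C$.

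Let $U=V\setminus(Z\cup\{\theta=0,\infty\})$. Choose a smooth projective compactification $X$ of $V\setminus Z$ such that $\D=X\setminus U$ is an snc divisor and $[1:\theta:y]$ extends to a morphism $X\to\PP^{n+1}$. Let $H$ be the pull-back of the hyperplane class. Then $H$ is nef and big, and
$$H\cdot C=1,\qquad -(K_X+\D)\cdot C=n-a.$$

It remains to show that an affine line $g$ in $U$ with $g(0)\in C$ has $H\cdot g\ge2$. The unit $\theta$ is constant on $g$, so $H\cdot g$ is the largest degree of the $y_{j,i}(t)$. Suppose that $y(t)=vt$ with $v\ne0$. Then $\sum_jP_j(v)t^j=0$, so $g$ lies in $S$, and $z_{j,l}(vt)=t^jz_{j,l}(v)$. Since $y_{j,l}^{\,j}=z_{j,l}-\theta^jz_{j,l+1}$, some $z_{j,l}(v)$ is non-zero. Hence $g$ meets $Z$, a contradiction.
\end{ex}

We turn to breaking. If the bubble may fall into the boundary, a short argument works in every characteristic. It combines the count of \cite{JLR} with the passage to an end of the tree in \cite{MP}.

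\begin{prop}\label{prop:strata}
Let $H$ be very ample, $q\ge1$ an integer, and $g$ an affine line in $\cX\setminus\D$ with $r(g)\ge(n+1)q$. Then some stratum contains an affine line of degree at most $H\cdot g/q$.
\end{prop}

\begin{proof}
We may suppose that $g$ is defined over a finitely generated field $F$ containing the roots of all the non-zero $G_j$. Choose distinct $t_1,\dots,t_q\in k$. The coordinates of the points $\bar g(t_i)$ generate a field $F_1$ of transcendence degree at most $nq$. For each $i$, scale $G$ so that one entry of $G(t_i)$ is $1$; its coefficients then generate the field of definition of $\bar g$. So we can choose successively one such coefficient $z_i$ for each $i$, with $z_1,\dots,z_q$ algebraically independent over $F_1$.

There is a discrete valuation of $F$ which is trivial on $F_1$ and negative on every $z_i$. Use it to embed $F$ in a field $L$ as in \S\ref{SS:discs}. The discs $B(t_i)$ have radius less than $1$, so they are disjoint. By \eqref{eq:mass} one of them, say $B$, has $0<e(B)\le H\cdot g/q$.

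The disc $B$ contains a root of some non-zero $G_j$. If $t\in B$ and $t'$ is a nearest such root, then $t'\in B$, and $|G_j(t')|\le|G_j(t)|$ for all $j$ by the ultrametric inequality. So $\max_j|G_j|$ attains its minimum on $B$, at a point $t_0$. The disc $B'=B(t_0)$ is contained in $B$. By minimality, the entries of $G^{B'}$ have no common zero modulo $s$. They have none over $L$ either, so Lemma \ref{lem:end} applies to $B'$.
\end{proof}

\begin{thm}\label{thm:anychar}
Let $k$ have any characteristic. Let $f:C\to\cX$ be a map from a smooth connected projective curve with $f(C)\not\subset\D$ and $(K_\cX+\D)\cdot C<0$.
\begin{enumerate}
\item[(i)] For general $c\in C$ there is an affine line in $\cX\setminus\D$ through $f(c)$.
\item[(ii)] For each nef $\Q$-divisor $H$, some stratum contains an affine line satisfying \eqref{eq:main}.
\end{enumerate}
\end{thm}

\begin{proof}
For (i), spread out the line of Proposition \ref{prop:large}. For (ii), let $H$ be very ample, take $g$ from Proposition \ref{prop:large} with $r_0=n+1$, and put $q=\lfloor r(g)/(n+1)\rfloor$. Then $q>\tau H\cdot g/(n+1)$, so Proposition \ref{prop:strata} gives a line of degree less than $(n+1)/\tau$. Let $\tau\to d/h$ and use Remark \ref{rmk:discrete}.
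\end{proof}

To stay out of the boundary we must show that the discs $B(t_i)$ are already ends. For this we use the whole deformation space of a free curve, and choose the valuation with more care.

\begin{prop}\label{prop:key}
Suppose that $k$ has characteristic zero and $\D$ is snc. Let $H$ be a nef $\Q$-divisor and $g_0$ a dominant affine line in $\cX\setminus\D$. Then there is a dominant affine line $g'$ in $\cX\setminus\D$ with
$$H\cdot g'\le(n+1)\,\frac{H\cdot g_0}{-(K_\cX+\D)\cdot g_0}.$$
\end{prop}

\begin{proof}
By Remark \ref{rmk:discrete} we may take $H$ very ample. Apply Lemma \ref{lem:count} and specialise to $k$. We get a map $\PP^1\to\cX$ which meets $\D$ at most at $\infty$, on which $T_\cX(-\log\D)$ is globally generated, and whose class is a multiple of that of $g_0$. Its deformations with the same pull-back of each $\D_i$ form a locally closed substack of the Deligne--Mumford stack of maps \cite{Ol}. Their tangent and obstruction spaces are $H^0$ and $H^1$ of the pull-back of $T_\cX(-\log\D)$. Indeed, a local equation of $\D_i$ pulls back to a unit times a fixed power of a parameter, and it is the unit which is deformed.

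So this substack is smooth at our map. Let $F$ be the function field of an irreducible \'etale neighbourhood, and $g:\PP^1_F\to\cX$ the generic map. Then $E=g^*T_\cX(-\log\D)$ is globally generated, and
\begin{equation}\label{eq:KS}
\Der(F/k)\longrightarrow H^0(\PP^1_F,E),\qquad\partial\mapsto\partial g,
\end{equation}
is an isomorphism. In particular $F$ has transcendence degree $N=\deg E+n$. Put $q=\lceil\deg E/(n+1)\rceil\ge1$, so that $N\ge(n+1)q$. It suffices to find a dominant affine line in $\cX\setminus\D$ of degree at most $H\cdot g/q$.

\smallskip
\emph{The valuation.} Fix a transcendence basis $y_1,\dots,y_n$ of $k(X)$. The $dy_j$ trivialise $\Omega_\cX$ generically. Write $y_j(t)\in F(t)$ for $y_j\circ g$. Let $u$ be a new variable. For each $p\in k(u)$ the point $\bar g(p)$ lies over the generic point of $X$, by \eqref{eq:KS} and global generation. So $y_j(p)\in F(u)$ is defined.

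Fix distinct $t_1,\dots,t_q\in k$. For each $i$, the elements $y_j(t_i+\lambda u)$, with $1\le j\le n$ and $\lambda\in k$, contain a transcendence basis of $F(u)$ over $k(u)$. Indeed, a derivation which kills them all gives a section of $E$ with infinitely many zeros, and so vanishes by \eqref{eq:KS}. We can therefore choose a transcendence basis
$$z_\alpha=y_{j(\alpha)}(p_\alpha),\qquad p_\alpha\in\{t_i+\lambda u:\ 1\le i\le q,\ \lambda\in k\},\qquad 1\le\alpha\le N,$$
of $F(u)$ over $k(u)$ in three rounds. First take a maximal independent subset of the $y_j(t_i)$; it has at most $nq$ elements. Then, for each $i$ in turn, add one element of the form $y_j(t_i+\lambda u)$, which is possible since $N\ge nq+q$. Finally complete the basis by any elements of the allowed form.

Let $\kappa$ be the algebraic closure of $k(z_1,\dots,z_N)$. By Puiseux's theorem $F(u)$ embeds over $k(z,u)$ in $L=\kappa((s))$, where $s$ is a root of $u$. We are now in the situation of \S\ref{SS:discs}. By the first round, all the $y_j(t_i)$ lie in $\kappa$. Since $k(X)$ is algebraic over $k(y)$, each $\bar g(t_i)$ is a $\kappa$-point of $X$, lying over the generic point.

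The disc $B(t_i)$ has radius at most $|u|$. Otherwise $y_j(t_i+\lambda u)\equiv y_j(t_i)$ modulo $s$ for all $j$ and $\lambda$. For the element chosen in the second round both sides lie in $\kappa$, so they would be equal, contrary to its independence from the first round. Hence the discs $B(t_i)$ are disjoint. By \eqref{eq:mass}, one of them, $B=B(t_i)$, has $0<e(B)\le H\cdot g/q$.

\begin{claim}\label{claim:key}
The entries of $G^B$ generate the unit ideal of $\fo[w]$.
\end{claim}

Granting this, Lemma \ref{lem:end} gives an affine line of degree $e(B)$ in a stratum. It sends $w=0$ to the generic point of $X$. So it is dominant and the stratum is $\cX\setminus\D$, which proves the proposition.

\smallskip
\emph{Proof of Claim \ref{claim:key}.} Take the coordinate $w=(t-t_i)/s^\rho$ on $B$, where $|s^\rho|\le|u|$. From the form of the $p_\alpha$ we see that
\begin{equation}\label{eq:dichotomy}
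\text{for each $\alpha$, either }\ w(p_\alpha)\in k\ \text{ or }\ w(p_\alpha)\notin\fo.
\end{equation}
Let $\partial_\alpha$ be the derivation of $\fo[w]$ which acts as $\partial/\partial z_\alpha$ on coefficients in $\kappa$ and kills $s$ and $w$. Let $\partial_s$ be differentiation in $s$, with $\kappa$ and $w$ constant. Put
$$\xi_\alpha=\partial_\alpha g,\qquad\eta=\partial_sg.$$
These are sections of $E=g^*T_\cX$ over $\A^1_L$. The $\partial_\alpha$ kill $t$ and $u$, so by \eqref{eq:KS} the $\xi_\alpha$ extend to a basis of $H^0(\PP^1_L,E)$. For a section $\xi$ of $E$ near $p_\alpha$, put $\varepsilon_\alpha(\xi)=\langle dy_{j(\alpha)},\xi\rangle(p_\alpha)\in L$. A derivation which kills $w$ and $w(p_\alpha)$ commutes with evaluation at $p_\alpha$. Therefore
\begin{equation}\label{eq:dual}
\varepsilon_\alpha(\xi_\beta)=\partial_\beta z_\alpha=\delta_{\alpha\beta},\qquad\text{and}\qquad\varepsilon_\alpha(\eta)=\partial_sz_\alpha=0\ \text{ if }w(p_\alpha)\in k.
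\end{equation}

Let $\Sigma=\PP^1_\fo$, with coordinate $w$. Inside the rational sections of $E$, let $\cG$ be the $\cO_\Sigma$-module generated by the $\xi_\alpha$. Its restriction to $\PP^1_L$ is $E$. It is a quotient of $\cO_\Sigma^N$, so $H^1(\Sigma,\cG)=0$. Over $\A^1_\fo$ put $\cG'=\cG+\cO_\Sigma\,\eta$. We will show that $\cG'=\cG$.

The two sheaves agree on $\A^1_L$. They also agree near the point $o=\{s=w=0\}$. To see this, note that by the definition of $B(t_i)$ the map $\bar g$ is regular at $o$, and it sends $o$ to the generic point of $X$. So the $y_j$ are regular at $o$, and in the trivialisation by the $dy_j$ the sections $\eta$ and $\xi_\alpha$ lie in $\cO_{\Sigma,o}^n$. The values $\xi_\alpha(o)=(\partial_\alpha y_j(t_i))_j$ span $\kappa^n$, because $y_1(t_i),\dots,y_n(t_i)\in\kappa$ are algebraically independent over $k$. Thus $\cG_o=\cO_{\Sigma,o}^n$, which contains $\eta$.

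It follows that $\cG'/\cG$ is supported at finitely many closed points of the special fibre. We extend $\cG'$ to $\Sigma$ by setting it equal to $\cG$ away from these points. Let $\xi$ be a global section of $\cG'$. It is a section of $E$ on $\PP^1_L$, so $\xi=\sum\varepsilon_\alpha(\xi)\xi_\alpha$. Near the specialisation of $p_\alpha$ in $\Sigma$ we can write $\xi=\sum_\beta a_\beta\xi_\beta+a'\eta$ with $a_\beta,a'\in\cO_\Sigma$, the last term being absent if $w(p_\alpha)\notin\fo$. By \eqref{eq:dichotomy} and \eqref{eq:dual},
$$\varepsilon_\alpha(\xi)=a_\alpha(p_\alpha)\in\fo.$$
Hence $\xi$ is a section of $\cG$, and $H^0(\cG')=H^0(\cG)$. As $H^1(\cG)=0$, we get $H^0(\cG'/\cG)=0$. The support is finite, so $\cG'=\cG$.

We can now write $\eta=\sum a_\alpha\xi_\alpha$ with $a_\alpha\in\fo[w]$. The derivation
$$D=\partial_s-\sum_\alpha a_\alpha\partial_\alpha$$
of $\fo[w]$ satisfies $Ds=1$ and $Dy_j=0$. So it kills the subfield $k(X)$ of $L(w)$, and in particular the ratios of the entries of $G^B$. Thus $DG^B=\psi\,G^B$ for some $\psi\in L(w)$. The entries of $G^B$ have no common factor in the factorial ring $\fo[w]$, so $\psi\in\fo[w]$. The ideal which they generate is therefore stable under $D$. It contains some power $s^l$, since the entries are coprime over $L$. Hence it contains $D^ls^l=l!$, which is a unit.
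\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Remark \ref{rmk:discrete} to the collection of affine lines in $\cX\setminus\D$ whose image has $f(C)$ in its closure. So let $H$ be very ample and $0<\tau<d/h$. Proposition \ref{prop:large} gives a member $g$ of the collection with $r(g)>\tau H\cdot g+n$. Let $\cS\subset\cX$ be the closure of its image.

Resolution of singularities commutes with \'etale maps \cite[Chapter 3]{Ko}. So there is a sequence of blow-ups $\cY\to\cS$ with $\cY$ smooth, such that the reduced inverse image $\D_\cY$ of $\D$ is snc. The moduli of $\cY$ is projective. The line $g$ dominates $\cS$, so it lifts to a dominant affine line in $\cY\setminus\D_\cY$. Lifting preserves $H\cdot g$ and does not decrease $r(g)$. By Lemma \ref{lem:count},
$$-(K_\cY+\D_\cY)\cdot g\ge r(g)-\dim\cY>\tau\,H\cdot g.$$
Proposition \ref{prop:key}, applied on $\cY$ to the pull-back of $H$, gives a dominant affine line $g'$ in $\cY\setminus\D_\cY$ with $H\cdot g'\le(n+1)/\tau$. Since $\cY\to\cS$ is birational, $g'$ projects to an affine line in $\cX\setminus\D$ which dominates $\cS$, and $\cS$ contains $f(C)$. Now let $\tau\to d/h$.
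\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
Suppose that $X$ has a covering family of $(K_\cX+\D)$-negative curves. Its geometric generic member is a curve over a larger algebraically closed field, and we lift it to $\cX$ by (F3). Theorem \ref{thm:main} over that field gives an affine line satisfying \eqref{eq:main}. Viewed over $k$, this line is dominant.

In (i), for each $0<\tau<\tau_0$ there is a covering family on which $K_\cX+\D+\tau H$ is negative, by \cite[Theorem 0.2]{BDPP} on a resolution of $X$. So the least degree of a dominant affine line is at most $(n+1)/\tau_0$. If $\D$ is snc, the first displayed inequality is Lemma \ref{lem:count}. The second holds because pseudo-effective divisors are non-negative on dominant families.

In (ii), take a resolution which is an isomorphism over the smooth locus, and on which the inverse image of the singular locus is a divisor $\D$. Let $H$ be the pull-back of $-K_X$. General complete intersection curves on $X$ miss the singular locus, so they form a covering family for which the right side of \eqref{eq:main} is $\dim X+1$.
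\end{proof}

\section{The cone theorem}

The characteristic is again arbitrary, and $\D$ is snc. Write $\omega=K_\cX+\D$. Let $\Gamma\subset X$ be an integral curve with $\omega\cdot\Gamma<0$, and let $I$ index the components of $\D$ which contain it. Apply (F3) and Theorem \ref{thm:anychar}(ii) on the component of $\bigcap_{i\in I}\D_i$ containing $\Gamma$, with boundary $\sum_{j\notin I}\D_j$. By adjunction, for each nef $\Q$-divisor $H$ we get an affine line $g$ in a stratum with
\begin{equation}\label{eq:stratum}
H\cdot g\le(n+1)\,\frac{H\cdot\Gamma}{-\omega\cdot\Gamma}.
\end{equation}
No further breaking is needed, because \eqref{eq:stratum} itself bounds $-\omega\cdot g$ when $H$ approaches the boundary of the nef cone.

\begin{prop}\label{prop:face}
Suppose that $\omega$ is not nef. Let $A$ be an ample $\Q$-divisor and $t_0=\max\{t: A+t\omega\text{ is nef}\}$. Then some stratum contains an affine line $g$ with $(A+t_0\omega)\cdot g=0$ and $0<-\omega\cdot g\le n+1$.
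\end{prop}

\begin{proof}
For rational $0<t<t_0$ the divisor $H_t=A+t\omega$ is ample, and the infimum of $H_t\cdot\Gamma/(-\omega\cdot\Gamma)$ over $\omega$-negative curves is $t_0-t$. By \eqref{eq:stratum} and Remark \ref{rmk:discrete} there is a line $g_t$ in a stratum with
$$(A+t_0\omega)\cdot g_t+(t_0-t)(-\omega\cdot g_t)=H_t\cdot g_t\le(n+1)(t_0-t).$$
Hence $-\omega\cdot g_t\le n+1$, and so $A\cdot g_t\le(n+1)t_0$. The $g_t$ therefore lie in finitely many numerical classes. One class $[g]$ occurs for a sequence $t\to t_0$. It satisfies $(A+t_0\omega)\cdot g=0$, and so $\omega\cdot g<0$.
\end{proof}

The rest is the usual convexity argument.

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let the $g_i$ represent all the classes of affine lines in strata with $0<-\omega\cdot g\le n+1$. Fix an ample $A_0$. For each $\epsilon>0$ only finitely many $g_i$ have $(\omega+\epsilon A_0)\cdot g_i<0$, since these satisfy $A_0\cdot g_i<(n+1)/\epsilon$. This gives local discreteness.

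Let $\Lambda$ be the closure of $\NE(X)_{\omega\ge0}+\sum\R_+[g_i]$, and suppose $\Lambda\neq\NE(X)$. Then there is a $\Q$-divisor $M$ which is positive on $\Lambda\setminus\{0\}$ and not nef. The half-line $\{M-c\,\omega:c\ge0\}$ meets the ample cone. Otherwise a separating hyperplane would give a non-zero $z\in\NE(X)$ with $\omega\cdot z\ge0$ and $M\cdot z\le0$. So $M=A+c\,\omega$ with $A$ an ample $\Q$-divisor. As $M$ is not nef, $c>t_0$ in the notation of Proposition \ref{prop:face}. That proposition gives some $g_i$ with $M\cdot g_i<0$, a contradiction. Hence $\Lambda=\NE(X)$.

For each $\epsilon>0$, the sum of $\NE(X)_{\omega+\epsilon A_0\ge0}$ and finitely many of the rays $\R_+[g_i]$ is a closed cone containing $\Lambda$, so it equals $\NE(X)$. Therefore every $\omega$-negative extremal ray is one of the $\R_+[g_i]$. Since $\NE(X)$ is the convex hull of its extremal rays, the closure in the definition of $\Lambda$ can be dropped.
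\end{proof}

\end{document}
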